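\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\G}{\mathrm{G}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lh}{\mathfrak{h}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Curvature potentials and $\G_2$-metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a two-parameter family of complete metrics with holonomy $\G_2$ on $S^3\times\R^4$. Its general member has cohomogeneity four and is nevertheless given in closed form, by rational functions of four coordinates and one square root. The curvature is the Hessian of the inverse square root of a discriminant on the Lie algebra $\g_2$, and the geodesic flow is completely integrable. A similar potential produces a two-parameter family of complete metrics with holonomy $\Spin(7)$ on $\R^8$, generically of cohomogeneity five.
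\end{abstract}

\maketitle

\section{Introduction}

The first complete metrics with holonomy $\G_2$ were the three found by Bryant and Salamon \cite{BS}, and they are given by explicit formulae. A fourth explicit metric, on $S^3\times\R^4$, is due to Brandhuber, Gomis, Gubser and Gukov \cite{BGGG}. Many other complete examples have since been shown to exist, through the qualitative study of ordinary differential equations \cite{Bog,FHN2} or through analysis on collapsed circle bundles \cite{FHN1,Fos}; see \cite{FHN3} for recent progress. As far as we know, however, the list of complete simply-connected examples available in closed form has not grown since 2001, and its four members all have cohomogeneity one. Explicit metrics with less symmetry exist \cite{MS}, but they are incomplete. The situation is very different for hyperk\"ahler and Calabi-Yau metrics, where one has the Gibbons-Hawking ansatz and the theory of Hamiltonian $2$-forms \cite{ACG,AC}. The purpose of this paper is to give complete $\G_2$-metrics of cohomogeneity four in closed form.

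Our point of departure is the work of Conti and Madsen \cite{CM}. They imposed a pointwise condition on the intrinsic torsion of a hypersurface, and this reduced the $\G_2$ equations to a finite-dimensional problem governed by the discriminant of a cubic. Their condition forces the hypersurface to be locally homogeneous, and the only complete metric with full holonomy that results is that of Bryant and Salamon. We impose a pointwise condition on the curvature of the seven-manifold instead. The problem is again finite-dimensional, and again governed by the discriminant of a cubic, but there need not be any homogeneous hypersurface.

An element $A$ of $\g_2$ has eigenvalues $0,\pm iA_1,\pm iA_2,\pm iA_3$, with $\sum A_j=0$. The key observation is that the Hessian of the invariant function
\[
U=-\frac{\kappa}{\lvert(A_1-A_2)(A_1-A_3)(A_2-A_3)\rvert},
\]
viewed as an element of $S^2(\g_2)\subset S^2(\Lambda^2\R^7)$, satisfies the first Bianchi identity. Let $B_A$ and $R_A$ be the gradient and Hessian of $U$ at $A$. We look for a torsion-free structure, together with a section $A$ of its adjoint bundle and a vector field $\xi$, such that
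\begin{equation}\label{eq:main}
\nabla_XA=(X\wedge\xi)_\g,\qquad \nabla_X\xi=B_AX,\qquad R(X,Y)=R_A(X\wedge Y)_\g;
\end{equation}
the subscript denotes projection to the holonomy algebra. This system is closed. When $\kappa>0$ it keeps $A$ away from the poles of $U$, and the largest long root of $A$ is a convex function on the manifold. These two facts allow us to integrate \eqref{eq:main} globally, starting from the minimum set of that function. There is a second potential, on $\mathfrak{spin}(7)$, with the same properties.

The outcome is the pair of families in Table~\ref{table:families}. Each is parameterized by the triangle $0\leqslant p\leqslant q<1$ and consists of pairwise non-homothetic complete metrics with full holonomy and quadratic curvature decay (Theorem~\ref{thm:families}). One vertex of the triangle corresponds to a known metric of cohomogeneity one, much as the Schwarzschild metric sits in the Kerr family.

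\begin{table}[htp]
\centering
\begin{tabular}{ccccc}
\toprule
Holonomy & Manifold & Volume growth & Generic cohomogeneity & $p=q=0$\\
\midrule
$\G_2$ & $S^3\times\R^4$ & $r^6$ & $4$ & \cite{BGGG}\\
$\Spin(7)$ & $\R^8$ & $r^7$ & $5$ & $\mathbb A_8$ of \cite{CGLP}\\
\bottomrule
\end{tabular}
\medskip
\caption{The two families of complete metrics.}
\label{table:families}
\end{table}

In the $\G_2$ case we find three algebraic first integrals of \eqref{eq:main}. They give the metric explicitly, in the same sense as a Gibbons-Hawking metric is explicit: we obtain formulae for the metric on the orbits of a three-torus, the metric on the quotient and the curvature of the connection. The same functions show that the geodesic flow is completely integrable (Theorem~\ref{thm:closed}). For comparison, the infinitely many families on $S^3\times\R^4$ in \cite[Theorem~4.12]{Fos} are obtained perturbatively, near a collapsed limit. On $\R^8$, the only complete metric with holonomy $\Spin(7)$ that we know from the literature is $\mathbb A_8$.

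Several ideas are borrowed. Systems of the shape \eqref{eq:main} were introduced by Chi, Merkulov and Schwachh\"ofer \cite{CMS} in their construction of exotic affine holonomies; in their language, $B$ is an admissible map. The method of integration goes back to Cartan, and its use for global questions is modelled on Bryant's study of Bochner-K\"ahler metrics \cite{Bry}. The $2$-form $A$ is conformal Killing, so it plays the role that Hamiltonian $2$-forms play in \cite{ACG,AC} and Killing-Yano tensors play for black holes \cite{FKK}. The integrals of the geodesic flow come from the shift of argument of Mishchenko and Fomenko \cite{MF}.

\section{The curvature: invariant potentials}\label{sec:potential}

Let $(\G,V)$ stand for either $(\G_2,\R^7)$ or $(\Spin(7),\R^8)$, and put $n=\dim V$. We identify $\Lambda^2V$ with $\mathfrak{so}(V)$ by $\ip{A}{X\wedge Y}=\ip{AX}{Y}$. Write $\sigma_j=\frac i2dz_j\wedge d\bar z_j$, and let $\Omega$ be the wedge product of the $dz_j$. We realize the two groups as the stabilizers of
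\[
\varphi=e^0\wedge\textstyle\sum\sigma_j+\re\Omega\quad\text{on }\R e_0\oplus\C^3,\qquad
\Phi=\tfrac12\bigl(\sum\sigma_j\bigr)^2+\re\Omega\quad\text{on }\C^4.
\]
The orthogonal projection onto $\g$ satisfies
\begin{equation}\label{eq:proj}
(X\wedge\xi)_\g\,\xi=-\gamma\bigl(|\xi|^2X-\ip X\xi\xi\bigr),
\end{equation}
where $\gamma=\frac23$ for $\G_2$ and $\gamma=\frac34$ for $\Spin(7)$. For $\G_2$ we have, more precisely, $(X\wedge Y)_\g=X\wedge Y-\frac13(X\times Y)\times$.

The Cartan subalgebra $\lt$ consists of the forms $A=\sum A_j\sigma_j$ with $\sum A_j=0$; such an element multiplies $z_j$ by $iA_j$. The long roots are $A_j-A_k$. The short roots are $\pm A_j$ for $\G_2$ and $A_j+A_k$ for $\Spin(7)$. In the latter case $x_j=A_1+A_{j+1}$, $j=1,2,3$, are orthonormal coordinates on $\lt$. Consider the following open cone in $\lt$, and functions on it:
\[
\begin{array}{llll}
\G_2: & A_1>A_2>A_3, & D=(A_1-A_2)(A_1-A_3)(A_2-A_3), & f=A_1-A_3;\\[2pt]
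\Spin(7): & x_1>|x_2|,|x_3|, & D=(x_1^2-x_2^2)(x_1^2-x_3^2), & f=x_1.
\end{array}
\]
Let $\cU\subset\g$ be the set of elements conjugate to a point of the cone. Both $D$ and $f$ extend to invariant functions on $\cU$. These are analytic. Indeed, $f$ is a simple root of a polynomial with invariant coefficients; for $\G_2$ the square of $D$ is an invariant polynomial, and for $\Spin(7)$ it is the derivative of $\prod(\lambda-x_j^2)$ at $\lambda=f^2$ that equals $D$. Moreover, $D$ extends continuously to $\g$ by zero.

Denote the gradient of $f$ by $F_A$. On the cone it is the constant $F=(1,0,-1)$ or $F=\frac12(1,1,-1,-1)$, respectively. As $f(A)$ is the maximum of $\ip F{\cdot}$ on the orbit of $A$, it is the restriction of a convex function on $\g$. Our potential is
\[
U=-\kappa/D,\qquad \kappa=\tfrac{27}8;
\]
the value of $\kappa>0$ only fixes a scale. Invariance gives
\begin{equation}\label{eq:equiv}
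R_A[\zeta,A]=[\zeta,B_A],\qquad \zeta\in\g.
\end{equation}
Hence, for regular $A\in\lt$, the operator $R_A$ preserves $\lt$ and acts on the real root plane of $\alpha$ as the scalar $\alpha(B_A)/\alpha(A)$. We write $B_j$ for the entries of $B_A\in\lt$.

\begin{lemma}\label{lem:bianchi}
For every $A\in\cU$, the tensor $R_A\in S^2(\g)$ satisfies the first Bianchi identity.
\end{lemma}

\begin{proof}
We may assume that $A$ is a regular element of the cone. The identity says that the image of $R_A$ in $\Lambda^4V$ is zero. Let $b_{jk}$ be the eigenvalue for the root $A_j-A_k$, and let $a_j$ or $a_{jk}$ be those for the short roots. Put $S_{jk}=\partial^2U/\partial A_j\partial A_k$, where $U$ is extended so as to be constant in the direction $(1,\dots,1)$. Then $\lt$ and the long root planes contribute $2\sum_{j<k}(S_{jk}-b_{jk})\sigma_j\wedge\sigma_k$. An orthonormal basis of a short root plane is given by the real and imaginary parts of
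\[
\tfrac1{\sqrt6}(2e^0\wedge dz_1+i\,d\bar z_2\wedge d\bar z_3)\quad\text{or}\quad\tfrac12(dz_1\wedge dz_2-d\bar z_3\wedge d\bar z_4).
\]
This plane contributes $\frac23a_1(\sigma_2\wedge\sigma_3+e^0\wedge\im\Omega)$ or $a_{12}(\sigma_1\wedge\sigma_2+\sigma_3\wedge\sigma_4-\frac12\re\Omega)$, and the others follow by symmetry. So we must show that the short root eigenvalues sum to zero and that
\begin{equation}\label{eq:bianchi}
S_{kl}=b_{kl}-\tfrac13a_j\quad(\G_2),\qquad S_{jk}=b_{jk}-\tfrac12a_{jk}\quad(\Spin(7)).
\end{equation}
Here and later, in the $\G_2$ case, $(jkl)$ is a cyclic permutation of $(123)$.

For $\G_2$, put $d_j=(A_j-A_k)(A_j-A_l)$, so that $D=(A_k-A_l)d_j$. Differentiation gives
\begin{equation}\label{eq:B}
B_j=-\frac{3A_jU}{d_j},\qquad a_j=-\frac{3U}{d_j}=\frac{3\kappa(A_k-A_l)}{D^2},
\end{equation}
and therefore $\sum a_j=0$. Any function $U=\chi/(A_1-A_2)$ satisfies $S_{12}-b_{12}=\partial_1\partial_2\chi/(A_1-A_2)$. In our case the right-hand side equals $U/d_3$, as required. The other two equations follow by symmetry.

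For $\Spin(7)$, put $y_j=x_j^2$, and let $U_j$, $U_{jk}$ denote derivatives with respect to the $y_j$. We have $U_k=U/(y_1-y_k)$ for $k=2,3$, from which we obtain
\[
U_1+U_2+U_3=0,\qquad (y_j-y_k)U_{jk}=U_j-U_k.
\]
The short root eigenvalues are the $2U_j$, so they sum to zero. Since $b_{12}$ and $b_{34}$ belong to the roots $x_2\pm x_3$, the last two relations give
\begin{gather*}
S_{12}-S_{34}=-\partial_{x_2}\partial_{x_3}U=-4x_2x_3U_{23}=b_{12}-b_{34},\\
S_{12}+S_{34}=\tfrac12(\partial_{x_1}^2-\partial_{x_2}^2-\partial_{x_3}^2)U=-4U_1+2(y_2+y_3)U_{23}=b_{12}+b_{34}-2U_1.
\end{gather*}
These are two of the equations \eqref{eq:bianchi}. The relations used are symmetric in the $y_j$, so the remaining four hold as well.
\end{proof}

\begin{lemma}\label{lem:algebra}
Let $A,A'\in\cU$.
\begin{enumerate}
\item[(i)] The image of $R_A$ generates $\g$.
\item[(ii)] If $R_A$ and $R_{A'}$ are conjugate, then so are $A$ and $A'$. If $A$ is regular, the stabilizer of $R_A$ in $\g$ is a Cartan subalgebra.
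\item[(iii)] The form $\ip{F_AX}{B_AX}$ on $V$ is positive semi-definite, with kernel $\ker F_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The short root eigenvalues computed above never vanish, and the short root planes generate $\g$. This proves (i).

For (ii), suppose that $R_A=R_{A'}$. Maximal tori fixing $A$ and $A'$ are conjugate in the stabilizer of this tensor, so we may take $A,A'\in\lt$. We claim that then $A'=\pm A$. For $\G_2$, the $a_j$ determine $A$ up to a factor, by \eqref{eq:B}. For $\Spin(7)$, their signs single out the largest $y_j$, say $y_1$. The eigenvalue for the root $x_1+x_k$ is $2(x_1U_1+x_kU_k)/(x_1+x_k)$, and this determines $x_k/x_1$ because $U_1>0>U_k$. In both cases $A'$ is a multiple of $A$, and the claim follows by homogeneity. As $-1$ lies in the Weyl group, the first assertion holds. If the stabilizer of $R_A$ is larger than $\lt$, some root reflection fixes $R_A$ and so maps $A$ to $\pm A$. Then $A$ lies on a wall or is a multiple of a root; either way it is singular.

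For (iii), the form is $\sum F_jB_j|z_j|^2$. In the $\G_2$ case $B_1>0>B_3$, by \eqref{eq:B}. In the $\Spin(7)$ case the four numbers $2F_jB_j$ are
\begin{equation}\label{eq:weights}
\frac\kappa D\Bigl(\frac1{x_1\pm x_2}+\frac1{x_1\pm x_3}\Bigr)>0.\qedhere
\end{equation}
\end{proof}

\section{The structure equations}\label{sec:structure}

On the frame bundle, with tautological form $\theta$ and connection form $\omega$, the system \eqref{eq:main} reads
\begin{equation}\label{eq:structure}
\begin{aligned}
d\theta&=-\omega\wedge\theta, & d\omega&=-\omega\wedge\omega+R_A(\theta,\theta),\\
dA&=-[\omega,A]+(\theta\wedge\xi)_\g,\qquad & d\xi&=-\omega\xi+B_A\theta.
\end{aligned}
\end{equation}
Here $R_A(\theta,\theta)$ is the $2$-form $(u,u')\mapsto R_A(\theta u\wedge\theta u')_\g$. We shall abbreviate $R_A(X\wedge Y)_\g$ to $R_A(X,Y)$.

\begin{lemma}\label{lem:closed}
The system \eqref{eq:structure} is closed: the exterior derivatives of its equations are algebraic consequences of the equations.
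\end{lemma}

\begin{proof}
Given the equivariance of $B$ and $R$, there are four identities to check. The one for $\theta$ is Lemma~\ref{lem:bianchi}. The one for $\xi$ is
\[
R_A(X,Y)\xi=R_A(X,\xi)Y-R_A(Y,\xi)X,
\]
which is again the first Bianchi identity. The one for $A$ is
\[
[R_A(X,Y),A]=(Y\wedge B_AX-X\wedge B_AY)_\g=[(X\wedge Y)_\g,B_A].
\]
This follows from \eqref{eq:equiv}, because $R_A$ commutes with $\operatorname{ad}A$. Finally, the second Bianchi identity asks that the cyclic sum over $X,Y,Z$ of $U'''\bigl((Z\wedge\xi)_\g,(X\wedge Y)_\g,\zeta\bigr)$ be zero for all $\zeta\in\g$. This sum is the derivative, in the direction $\zeta$, of the cyclic sum of $\ip{R_A(Z,\xi)}{X\wedge Y}$, which vanishes for all $A$.
\end{proof}

\subsection{Extending solutions}

Let $H\subset\G$ be a closed subgroup and $N$ a principal $H$-bundle. A \emph{solution} on $N$ is an equivariant quadruplet $(\theta,\omega,A,\xi)$ that satisfies \eqref{eq:structure}, where $\theta$ and $\omega$ are $1$-forms with values in $V$ and $\g$, and $(A,\xi)$ is a map to $\cU\times V$. We also require that $(\theta,\omega)$ take the value $(0,\zeta)$ on the fundamental vector field of $\zeta\in\lh$.

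The solution is \emph{non-degenerate} if $\theta$ identifies the tangent spaces of $N/H$ with $V$. In that case $N\times_H\G$ is a torsion-free $\G$-structure on $N/H$ satisfying \eqref{eq:main}. Its holonomy group equals $\G$, by Lemma~\ref{lem:algebra}(i).

\begin{lemma}\label{lem:extend}
Suppose given a solution on $N$ and a smooth equivariant map $v\colon N\times\cU\times V\to V$ that is bounded when $\xi$ is bounded. Assume that the solution has $|\xi|^2-2U(A)$ constant. Then it extends uniquely to a solution on $N\times\R$ with $\theta(\partial_t)=v$ and $\omega(\partial_t)=0$.
\end{lemma}

\begin{proof}
Contracting \eqref{eq:structure} with $\partial_t$ gives the ordinary differential equations
\begin{equation}\label{eq:ode}
\partial_tA=(v\wedge\xi)_\g,\quad\partial_t\xi=B_Av,\quad
\mathcal L_{\partial_t}\theta=dv+\omega v,\quad\mathcal L_{\partial_t}\omega=R_A(v,\theta).
\end{equation}
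The first two preserve $e=|\xi|^2-2U$, which is positive. Hence $|\xi|^2\leqslant e$ and $D\geqslant2\kappa/e$. So $A$ grows at most linearly and stays in a subset of $\cU$ that is closed in $\g$, and $(A,\xi)$ exists for all $t$. The last two equations are linear in $(\theta,\omega)$. Their solution is equivariant, and it retains the prescribed values on $\partial_t$ and on the fundamental vector fields, since these values solve the same equations.

Consider the differences of the two sides in \eqref{eq:structure}. By construction these forms are annihilated by $\partial_t$, and by Lemma~\ref{lem:closed} their exterior derivatives lie in the algebraic ideal that they generate. They therefore satisfy a homogeneous linear differential equation in $t$. They vanish for $t=0$, hence identically.
\end{proof}

Of course, the bound on $v$ is only needed for each fixed point of $N$. One consequence of the lemma is local uniqueness. In normal coordinates, and in a radially parallel frame, a non-degenerate solution is the time-one extension of the constant data on $N=V$, with $v(w)=w$. So the germ of the metric is determined by the value of $(A,\xi)$ in one frame.

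\subsection{First integrals}

A $\G$-invariant function $C$ on $\cU\times V$ defines a function on any manifold satisfying \eqref{eq:main}. If $J=\partial_AC$ and $K=\partial_\xi C$ are its partial gradients, then
\begin{equation}\label{eq:gradient}
\nabla C=-J\xi-B_AK,\qquad [A,J]=(K\wedge\xi)_\g;
\end{equation}
the second equation expresses invariance. We call $C$ a \emph{first integral} if $J\xi+B_AK$ vanishes on all of $\cU\times V$.

In the $\G_2$ case we need two polynomial invariants,
\[
\nu=-\tfrac13\ip{A^3}{\xi\times},\qquad\tau=\varphi(\xi,A\xi,A^2\xi).
\]
For $A$ in the cone and $\xi=se_0+z$, they are
\begin{equation}\label{eq:nutau}
\nu=A_1A_2A_3\,s,\qquad\tau=s\textstyle\sum A_j^3|z_j|^2-D\im(z_1z_2z_3).
\end{equation}

\begin{proposition}\label{prop:integrals}
The functions
\[
C_1=|\xi|^2-2U,\qquad C_2=|A|^2|\xi|^2-\gamma^{-1}|A\xi|^2+\tilde U
\]
are first integrals, where $\tilde U=-\frac32|A|^2U$ for $\G_2$ and $\tilde U=-\frac43(|A|^2+f^2)U$ for $\Spin(7)$. For $\G_2$, a third first integral is
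\[
C_3=\bigl(|\xi|^2-\tfrac94U\bigr)\nu-\tfrac14\tau.
\]
\end{proposition}

\begin{proof}
The claim for $C_1$ is immediate. For the others, we take $A$ in the cone and differentiate along $X\in V$. Thus $A$ moves in the direction $E=(X\wedge\xi)_\g$, and $\xi$ in the direction $BX$, where $B=B_A$.

By \eqref{eq:proj}, the first two terms of $C_2$ have derivative
\[
\ip{(2|A|^2B+2\gamma^{-1}A^2B)X}\xi,
\]
and the matrix product $A^2B$ has entries $-A_j^2B_j$. So we need the gradient of $\tilde U$ to have entries $(2\gamma^{-1}A_j^2-2|A|^2)B_j$. For $\G_2$ this follows from \eqref{eq:B} and $d_j=3A_j^2-\frac12|A|^2$. For $\Spin(7)$ these entries sum to zero, because $\sum U_j=0$. By Euler's identity, they define the element of $\lt$ with $x_j$-components
\[
-\tfrac43\bigl((|A|^2+x_j^2)\partial_{x_j}U+4x_jU\bigr).
\]
This is $\partial_{x_j}\tilde U$, since $U_k=U/(y_1-y_k)$ for $k=2,3$.

Turning to $C_3$, put $\Psi=\varphi(\xi,A^2\xi,X)$. We claim that
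\begin{equation}\label{eq:flat}
\partial_A\nu(E)=\tfrac13\Psi,\qquad\partial_A\tau(E)=\tfrac43|\xi|^2\Psi.
\end{equation}
We may assume $X\perp\xi$, and we shall use $\varphi(\xi,A\xi,AY)=-\varphi(\xi,A^2\xi,Y)$, which holds because $A$ annihilates $\varphi$. Let $\Xi=\xi\times$. As $[A,[A,\Xi]]=(A^2\xi)\times$ is orthogonal to $\g$, we have $\partial_A\nu(E)=-\ip E{A\Xi A}$. Now $\ip{X\wedge\xi}{A\Xi A}=-\Psi$, while
\[
\ip{w\times}{A\Xi A}=-|A|^2\ip\xi w-2\ip{A^2\xi}w.
\]
Both sides of this identity are symmetric in $\xi,w$ and invariant under the maximal torus, so it is enough to check it for $\xi=w=e_0$ and for a unit vector in the $z_1$-plane. There the left-hand side equals $-|A|^2$ and $2A_2A_3$, respectively. Taking $w=X\times\xi$ gives the first part of \eqref{eq:flat}. For the second, write
\[
\partial_A\tau(E)=\varphi(\xi,E\xi,A^2\xi)+\varphi(\xi,A\xi,AE\xi)+\varphi(\xi,A\xi,EA\xi).
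\]
The first two terms both equal $\frac23|\xi|^2\Psi$, by \eqref{eq:proj}. The third is a multiple of $\ip{\xi\times A\xi}{(X\times\xi)\times A\xi}$, which is zero because $\xi$ is orthogonal to $X\times\xi$ and to $A\xi$.

Since $Be_0=0$, moving $\xi$ along $BX$ does not affect $\nu$. In view of \eqref{eq:flat}, we are left with
\[
-4\,dC_3(X)=\nu\ip{BX}\xi+\partial_\xi\tau(BX)+3U\Psi.
\]
Let $X_j$ be the complex components of $X$, and put $\lambda_j=\im(\bar z_jX_j)$ and $\mu_j=\re(X_jz_kz_l)$. Then
\begin{gather*}
\ip{BX}\xi=-\textstyle\sum B_j\lambda_j,\qquad\partial_\xi\tau(BX)=-2s\sum A_j^3B_j\lambda_j-D\sum B_j\mu_j,\\
\Psi=-s\textstyle\sum A_j^2\lambda_j-\sum A_j(A_k-A_l)\mu_j.
\end{gather*}
By \eqref{eq:B}, the coefficient of $\mu_j$ vanishes. The coefficient of $s\lambda_j$ is $A_jB_j(d_j-2A_j^2-A_kA_l)$, which vanishes too.
\end{proof}

\begin{lemma}\label{lem:killing}
If $C$ is a first integral, then $K=\partial_\xi C$ is a Killing vector field with $\nabla K=-\partial_AC$. It preserves the $\G$-structure, $A$ and $\xi$. In particular, any two such fields commute.
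\end{lemma}

\begin{proof}
Differentiate the identity $\ip J{X\wedge\xi}+\ip K{B_AX}=0$ with respect to $\xi$, in the direction $Y$. The result is $\ip{\nabla_XK}Y+\ip J{X\wedge Y}=0$, so $\nabla K=-J\in\g$. By \eqref{eq:gradient}, both $\mathcal L_K\xi=B_AK+J\xi$ and $\mathcal L_KA=(K\wedge\xi)_\g+[J,A]$ vanish.
\end{proof}

\section{Complete metrics}\label{sec:complete}

\subsection{Integrating the gradient flow}

On any manifold satisfying \eqref{eq:main}, we have $\nabla f=-F_A\xi$ and
\begin{equation}\label{eq:convex}
\Hess f(X,X)=f''\bigl((X\wedge\xi)_\g,(X\wedge\xi)_\g\bigr)+\ip{F_AX}{B_AX}\geqslant0,
\end{equation}
by Lemma~\ref{lem:algebra}(iii). So $f$ is convex, and its Hessian is positive definite on the orthogonal complement of $\ker F_A$. Let $W=\ker F$; this is an associative three-plane for $\G_2$, and zero for $\Spin(7)$.

\begin{proposition}\label{prop:complete}
Suppose that $H$ fixes $F$, and let $Q$ be a principal $H$-bundle over a compact connected manifold $\Sigma$. Assume that $Q$ carries a solution with $F_A=F$, $f$ constant and $\xi\in W$, and that $\theta$ identifies $T\Sigma$ with $W$. Then $M=Q\times_HW^\perp$ carries a complete metric with holonomy $\G$ satisfying \eqref{eq:main}. The function $f$ is proper, and its critical set is the zero section $\Sigma$, where it attains its minimum.
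\end{proposition}

\begin{proof}
Pull the solution back to $Q\times W^\perp$, apply Lemma~\ref{lem:extend} with $v(u,w)=w$, and restrict to $t=1$. Along $w=0$, \eqref{eq:ode} shows that the new tautological form is $\theta+dw$. So we have a non-degenerate solution near the zero section of $M$. The function $f$ is constant and critical on $\Sigma$, and its Hessian is positive definite in the normal directions. By the Morse-Bott lemma, $\Sigma$ has a compact neighbourhood $M_0$ that is a disc bundle, is bounded by a level set of $f$, and contains no other critical points.

Now restrict the solution to $\partial M_0$ and apply Lemma~\ref{lem:extend} with $v=-F_A\xi$. For small $|t|$, the result is the original solution expressed in terms of the gradient flow of $f$; in particular it is non-degenerate. As $v$ is a $\G$-equivariant function of $(A,\xi)$, the equations \eqref{eq:structure} express $dv+\omega v$ as a linear function of $\theta$. So the equation for $\theta$ in \eqref{eq:ode} is linear and homogeneous, and $\theta$ is non-degenerate for all $t$. We obtain a metric on $M_0\cup(\partial M_0\times[0,\infty))\cong M$, with $\partial_t=\nabla f$ on the end.

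By \eqref{eq:convex}, $|\nabla f|$ does not decrease along the flow. It is therefore bounded away from zero on the end, and $f$ is proper. Since $|\xi|^2\leqslant C_1$, the gradient of $f$ is bounded. Hence the metric is complete.
\end{proof}

\begin{proposition}\label{prop:asymptotics}
For the metrics of Proposition~\ref{prop:complete}, let $r$ be the distance from a point, and let $e$ be the value of $C_1$. Then $|R|=O(r^{-2})$ and $|\xi|^2=e+O(r^{-2})$, and the volume of a large ball of radius $r$ is comparable to $r^{n-1}$.
\end{proposition}

\begin{proof}
Where $\xi\neq0$, let $A^\xi$ be the component of $A$ in the stabilizer of $\xi$. The remainder $A-A^\xi$ has the form $(X\wedge\xi)_\g$, and \eqref{eq:proj} gives $C_2=|\xi|^2|A^\xi|^2+\tilde U$. Since $\tilde U\geqslant|A|^2|U|$, we find $|U|=O(|A|^{-2})$. As $|A|$ is proper, it follows that $|\xi|^2=e+O(|A|^{-2})$ and that $A^\xi$ is bounded outside a compact set.

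The element $(X\wedge\xi)_\g$ is conjugate to a multiple of $(\sigma_1)_\g$. On the corresponding ray in a closed Weyl chamber, exactly two of the linear factors of $D$ are non-zero. So on $M$ two factors are $O(|A|)$ and the others are bounded. As $|A|^2/D$ is bounded, every factor is bounded away from zero. The formulae in the proof of Lemma~\ref{lem:bianchi} then show that $B_A$, the $S_{jk}$ and the short root eigenvalues are $O(|U|)$. By \eqref{eq:bianchi}, the same holds for the $b_{jk}$. Thus $|B_A|+|R_A|=O(|A|^{-2})$.

Finally, consider $Z=\frac12\nabla|A|^2=-A\xi$. We have
\[
|Z|^2=\gamma e|A|^2+O(1),\qquad\operatorname{div}Z=(n-1)\gamma e+O(|A|^{-1}),
\]
the latter by \eqref{eq:proj}. The first estimate shows that $|A|$ is comparable to $r$ at infinity. Together they show that, up to bounded factors, the flow of $Z$ multiplies $|A|$ by $\exp(\gamma et)$ and volumes by $\exp((n-1)\gamma et)$.
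\end{proof}

\subsection{The three-sphere}

Let $\G=\G_2$, and let $H\cong\mathrm U(2)$ be the centralizer of $F$. Then $W$ is spanned by $e_0$ and the $z_2$-plane. The Lie algebra $\lh$ is the sum of $\R F$ and a copy of $\mathfrak{su}(2)$, whose elements $\hat c$, $c\in W$, act on $W$ as $c\times$. For instance, $\hat e_0=(-\frac12,1,-\frac12)$. For $X,Y\in W$ we have $(X\wedge Y)_\g=\frac23\widehat{X\times Y}$.

If $A=\frac12fF+\hat a$ with $3|a|<f$, then $F_A=F$ and $D=\frac14f(f^2-9|a|^2)$. Take $f=3$ and write $y=|a|^2$. Then $2U=-1/(1-y)$, and $B_A$ is the sum of a multiple of $F$, depending only on $y$, and $\hat b$, where
\[
b=b(a)=-\tfrac23(1-y)^{-2}a.
\]

\begin{lemma}\label{lem:sphere}
Let $0\leqslant p\leqslant q<1$. The trivial $H$-bundle over $\Sigma=S^3$ carries a solution as in Proposition~\ref{prop:complete}, with $A=\frac32F+\hat a$, for which $|a|$ ranges over $[p,q]$. It has
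\begin{equation}\label{eq:em}
C_1=e=\frac1{(1-p^2)(1-q^2)},\qquad\ip a\xi=m=pq\sqrt e.
\end{equation}
\end{lemma}

\begin{proof}
We first construct an oriented metric on $\Sigma$, and vector fields $a,\xi$, such that
\begin{equation}\label{eq:three}
\nabla_Xa=\tfrac23X\times\xi,\qquad\nabla_X\xi=b\times X,\qquad R^\Sigma(X,Y)=\tfrac23\,db_a(X\times Y)\times.
\end{equation}
Write the points of $S^3\subset\C^2$ as $(\zeta_1,\zeta_2)=(e^{i\psi_1}\cos\rho,e^{i\psi_2}\sin\rho)$. Put $p'=1-p^2$, $q'=1-q^2$, $\ell^2=\frac94p'q'$ and $y=p^2|\zeta_1|^2+q^2|\zeta_2|^2$. The tensor
\[
g_\Sigma=\ell^2\Bigl(q'|d\zeta_1|^2+p'|d\zeta_2|^2-\frac{p'q'}{1-y}\bigl(q|\zeta_1|^2d\psi_1+p|\zeta_2|^2d\psi_2\bigr)^2\Bigr)
\]
is smooth, and positive definite along the circles $\zeta_1=0$ and $\zeta_2=0$. It is positive definite elsewhere too, for in terms of $\phi_1=q'\psi_1$ and $\phi_2=p'\psi_2$ it equals
\[
\ell^2\Bigl((1-y)d\rho^2+\cos^2\!\rho\,d\phi_1^2+\sin^2\!\rho\,d\phi_2^2+\frac{\sin^2\!\rho\cos^2\!\rho}{1-y}(q\,d\phi_1-p\,d\phi_2)^2\Bigr).
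\]
The commuting Killing fields
\[
a=\ell^{-1}(p\,\partial_{\phi_1}+q\,\partial_{\phi_2}),\qquad\xi=\sqrt e\,\ell^{-1}(q\,\partial_{\phi_1}+p\,\partial_{\phi_2})
\]
satisfy
\[
|a|^2=y,\qquad\ip a\xi=m,\qquad|\xi|^2=e-\frac1{1-y},\qquad|dy|^2=\tfrac{16}9|a\wedge\xi|^2.
\]

By continuity it suffices to prove \eqref{eq:three} for $p<q$, away from the two circles. There we can choose linear combinations $t_1,t_2$ of the angles with $a=\partial_{t_1}$ and $\xi=\partial_{t_2}$. We orient $\Sigma$ by $\vol=-\frac34dy\wedge dt_1\wedge dt_2$; this orientation does not depend on $(p,q)$. Then
\begin{gather*}
da^\flat=dy\wedge dt_1=-\tfrac43\,\xi\lrcorner\vol,\\
d\xi^\flat=-(1-y)^{-2}dy\wedge dt_2=-\tfrac43(1-y)^{-2}a\lrcorner\vol,
\end{gather*}
which are the first two equations of \eqref{eq:three}. Any Killing field $K$ satisfies $R^\Sigma(X,K)=\nabla_X(\nabla K)$. Therefore
\[
R^\Sigma(X,\xi)=\tfrac23\,db_a(X\times\xi)\times,\qquad R^\Sigma(X,a)=\tfrac23(X\times b)\times=\tfrac23\,db_a(X\times a)\times.
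\]
The bivectors $X\wedge a$ and $X\wedge\xi$ span $\Lambda^2T\Sigma$, so the third equation holds as well.

An oriented orthonormal frame on $\Sigma$ now defines $\theta$ on $Q=\Sigma\times H$. For $\omega$, we take the Levi-Civita connection plus $\beta F$, where $\beta$ is a $1$-form on $\Sigma$. By \eqref{eq:three}, all of \eqref{eq:structure} holds, except possibly the $F$-component of the curvature equation. The latter prescribes $d\beta$ to be a certain function of $y$ times $a\lrcorner\vol$. This $2$-form is closed, because $a$ is divergence-free and preserves $y$. As $H^2(S^3)=0$, we can choose $\beta$ accordingly.
\end{proof}

\subsection{The two families}

We shall need the first integrals near these data. On the set of pairs $(A,\xi)$ with $A=\frac12fF+\hat a$ and $\xi\in W$, put $e=C_1$ and $m=\ip a\xi$. Here $|A|^2=\frac12f^2+\frac32|a|^2$, $\nu=\frac14m(|a|^2-f^2)$ and $\tau=m|a\times\xi|^2$. Substituting, we find
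\begin{equation}\label{eq:restricted}
C_2=\tfrac12f^2e+\tfrac32m^2-\frac\kappa f,\qquad C_3=\frac m4\Bigl(m^2-f^2e-\frac\kappa f\Bigr).
\end{equation}

\begin{lemma}\label{lem:independent}
Let $p<q$. At a point of $\Sigma$ where $a\times\xi\neq0$, the span of the Killing fields $K_\alpha=\partial_\xi C_\alpha$, $\alpha=1,2,3$, contains fields with values $a$ and $\xi$. It also contains a field that vanishes at the point and has covariant derivative $F$. In particular, the $K_\alpha$ are linearly independent.
\end{lemma}

\begin{proof}
The pair $(A,\xi)$ is fixed by $\exp(\R F)$, so the gradients of the $C_\alpha$ lie in $\lh\oplus W$ and can be read off from \eqref{eq:restricted}. At $f=3$, the Jacobian of $(C_2,4C_3)$ with respect to $(f,m)$ is $27\bigl(em^2-(e+\frac18)^2\bigr)$. This is negative, as $m^2<e$. So the $dC_\alpha$ span the same space as $de$, $dm$ and $df$. The $\xi$-gradients of these are $2\xi$, $a$ and $0$, and the $A$-gradient of $f$ is $F$. Now apply Lemma~\ref{lem:killing}.
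\end{proof}

\begin{theorem}\label{thm:families}
For every $(p,q)$ with $0\leqslant p\leqslant q<1$ there are a complete metric with holonomy $\G_2$ on $S^3\times\R^4$ and a complete metric with holonomy $\Spin(7)$ on $\R^8$, each satisfying \eqref{eq:main}. They have quadratic curvature decay, and volume growth of order $6$ and $7$, respectively. Distinct parameters give non-homothetic metrics.

The identity component of the isometry group is a three-torus when $p<q$ in the $\G_2$ case, and when $0<p<q$ in the $\Spin(7)$ case. The cohomogeneity is then four and five, respectively.
\end{theorem}

\begin{proof}
For $\G_2$, apply Proposition~\ref{prop:complete} to the data of Lemma~\ref{lem:sphere}. For $\Spin(7)$, let $A^0\in\lt$ be given by $(x_1,x_2,x_3)=(1,q,p)$, and let $H$ be its stabilizer. Take $\Sigma$ to be a point and $Q=H$, with $\theta=0$, $\omega$ the Maurer-Cartan form, $A=A^0$ and $\xi=0$. This is a solution, and Proposition~\ref{prop:complete} applies. In both cases the asymptotic statements are Proposition~\ref{prop:asymptotics}.

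In adapted frames, the differential of a homothety between two of the metrics normalizes $\G$, so it lies in $\R^*\cdot\G$. By Lemma~\ref{lem:algebra}(ii) and the homogeneity of $U$, the homothety preserves the conjugacy class of $A$ up to a constant factor. It therefore matches the minimum sets of $f$, and the factor is one, because the minimum value of $f$ does not depend on $(p,q)$. The conjugacy classes of $A$ along $\Sigma$ determine $(p,q)$. Hence the parameters agree.

In particular, isometries preserve $\Sigma$, so the isometry group is compact. In the $\Spin(7)$ case it fixes the origin. It contains $H$, which acts on $Q$ by left translations and hence on $M$. If $0<p<q$ then $A^0$ is regular, and the identity component is the torus $H$, by Lemma~\ref{lem:algebra}(ii).

In the $\G_2$ case with $p<q$, isometries preserve the circle $\{|a|=q\}\subset\Sigma$, along which $A$ is regular. By Lemma~\ref{lem:algebra}(ii) the isotropy there has dimension at most two, so the group has dimension at most three. Lemmas~\ref{lem:killing} and~\ref{lem:independent} provide three independent commuting Killing fields. Finally, an effective torus action has trivial principal stabilizer.
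\end{proof}

\subsection{The closed form}

Let $M$ be one of the $\G_2$-manifolds, with $p<q$. By \eqref{eq:em} and \eqref{eq:restricted}, the first integrals take the values
\[
C_1=e,\qquad C_2=c_2=\tfrac92e+\tfrac32m^2-\tfrac98,\qquad C_3=c_3=\tfrac14m\bigl(m^2-9e-\tfrac98\bigr).
\]
On the open dense set where $A$ is regular, there is a frame in which $A\in\lt$ and $A_1>A_2>0$; it is unique up to the maximal torus. In this frame write $\xi=se_0+z$, and put $u_j=|z_j|^2$ and $\Pi=z_1z_2z_3$. Together with $A_1$, $A_2$ and $s$, these are functions on $M$, and they determine the $\G_2$-orbit of $(A,\xi)$. Proposition~\ref{prop:integrals} and \eqref{eq:nutau} give
\begin{equation}\label{eq:variety}
\begin{aligned}
u_1+u_2+u_3&=e+2U-s^2,\\
\tfrac32\textstyle\sum A_j^2u_j&=|A|^2\bigl(e+\tfrac12U\bigr)-c_2,\\
D\im\Pi&=s\textstyle\sum A_j^3u_j-(4e-U)A_1A_2A_3\,s+4c_3,\\
(\re\Pi)^2&=u_1u_2u_3-(\im\Pi)^2.
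\end{aligned}
\end{equation}
Thus $u_1$, $u_3$ and $\im\Pi$ are rational functions of
\[
w=(w^1,\dots,w^4)=(A_1,A_2,s,u_2),
\]
and $\re\Pi$ is the square root of such a function. Set
\[
k_{\alpha\beta}=\ip{K_\alpha}{K_\beta},\qquad h^{ij}=\ip{\nabla w^i}{\nabla w^j},
\]
where $K_\alpha=\partial_\xi C_\alpha$ and the gradients are given by \eqref{eq:gradient}. Denote the inverse matrices by $k^{\alpha\beta}$ and $h_{ij}$.

\begin{theorem}\label{thm:closed}
Let $M=S^3\times\R^4$ carry the $\G_2$-metric with parameters $p<q$.
\begin{enumerate}
\item[(i)] The $w^i$ are local coordinates on an open dense subset of $M/T^3$. Over this set,
\[
g=\sum k_{\alpha\beta}\,\vartheta^\alpha\vartheta^\beta+\sum h_{ij}\,dw^idw^j,
\]
where the connection forms $\vartheta^\alpha$ are dual to the $K_\alpha$ and have curvature
\[
d\vartheta^\alpha(\nabla w^i,\nabla w^j)=-2\sum_\beta k^{\alpha\beta}\ip{\partial_AC_\beta}{\nabla w^i\wedge\nabla w^j}.
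\]
All these coefficients are rational functions of $w$ and the square root $\re\Pi$ determined by \eqref{eq:variety}.
\item[(ii)] The geodesic flow is completely integrable. For $\eta\in TM$, the coefficients of the positive powers of $t$ in $C_\alpha(A,\xi+t\eta)$, $\alpha=1,2,3$, are seven Poisson-commuting functions, one of which is $|\eta|^2$. They are independent on an open dense set.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Two points at which $(A,\xi)$ has the same orbit have isometric neighbourhoods, by local uniqueness. As $M$ is complete, simply-connected and analytic, such a local isometry extends to $M$ \cite[Corollary~VI.6.4]{KN}. By \eqref{eq:variety}, each fibre of $w$ therefore lies in at most two orbits of the isometry group, which is compact of dimension three. So the analytic map $w$ has rank four on an open dense set.

The expression for $g$ is the orthogonal splitting along the torus orbits, with $\vartheta^\alpha=\sum k^{\alpha\beta}K_\beta^\flat$. The formula for the curvature follows from $\nabla K_\beta=-\partial_AC_\beta$. For $A\in\lt$, the $\lt$-component of $\partial_Aw^i$ is constant, and the second equation of \eqref{eq:gradient} gives its other components, with denominators the roots of $A$. So $k_{\alpha\beta}$, $h^{ij}$ and the pairings in the curvature formula are torus-invariant polynomials in $\xi$, with coefficients rational in $A$. Such polynomials are generated by $s$, the $u_j$, $\re\Pi$ and $\im\Pi$.

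(ii) Put $\xi_t=\xi+t\eta$, and let $I=C(A,\xi_t)$ and $I'=C'(A,\xi_{t'})$, where $C$ and $C'$ are first integrals. Let $J,K$ and $J',K'$ be their partial gradients at these two points. The vertical gradient of $I$ is $tK$. Since $C$ is a first integral, the horizontal derivative of $I$ along $X$ is $-t\ip J{X\wedge\eta}$. Hence, up to sign,
\[
\{I,I'\}=tt'\bigl(\ip{J'}{K\wedge\eta}-\ip J{K'\wedge\eta}\bigr).
\]
Pair the first integral conditions for $C$ and $C'$ with $K'$ and $K$, respectively, and add. Then pair the invariance conditions in \eqref{eq:gradient} with $J'$ and $J$, and add. This gives
\[
\ip J{K'\wedge\xi_t}+\ip{J'}{K\wedge\xi_{t'}}=0=\ip J{K'\wedge\xi_{t'}}+\ip{J'}{K\wedge\xi_t}.
\]
Subtracting, we see that $\{I,I'\}=0$ for $t\neq t'$, and so for all $t,t'$. The $C_\alpha$ have degrees $2$, $2$ and $3$ in $\xi$, so we obtain seven commuting functions.

By analyticity, it is enough to prove independence at one point. Choose a point of $\Sigma$ with $a\times\xi\neq0$. Choose a frame in which $a=A_2e_0$ and $\xi=se_0+(0,z_2,0)$, with $z_2>0$, and let $\eta=(1,0,1)\in\C^3$. By Lemma~\ref{lem:independent}, two combinations of the linear integrals have vertical gradients $a$ and $\xi$. A third has zero vertical gradient and horizontal gradient $\pm F\eta\neq0$.

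We read off the vertical gradients of the other four from \eqref{eq:nutau}. That of the cubic integral lies in $W$ and has $z_2$-component $\frac i4D$, so it is independent of $a$ and $\xi$. Those of the three quadratic integrals lie in $W^\perp$. Two of them are real and span the same plane as $\eta$ and $A^2\eta$, which are independent because $A_1^2\neq A_3^2$. The last has a $z_1$-component with imaginary part $\frac14Dz_2\neq0$. So the seven differentials are independent.
\end{proof}

\begin{remark}
For $p=q=0$ both metrics have cohomogeneity one, and \eqref{eq:main} is easily integrated along a geodesic normal to $\Sigma$. For $\G_2$, the sphere $\Sigma$ is round. With $\varrho=3A_1$ in a suitable frame, one finds $|\xi|^2=(\varrho^2-\frac{81}4)/(\varrho^2-\frac94)$, and recognizes the metric of \cite{BGGG}. For $\Spin(7)$, one finds $x=(1+t,t,t)$ and $|\xi|^2=e(\varrho-1)(\varrho+3)/(\varrho+1)^2$, where $\varrho=1+4t$; this is the metric $\mathbb A_8$ of \cite{CGLP}. These identifications are not used in the proofs.
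\end{remark}

\begin{remark}
On $\R^8$, the Killing field $\xi$ vanishes only at the origin. By \eqref{eq:weights}, its weights there are proportional to $(1\pm q)^{-1}+(1\pm p)^{-1}$. So for all rational $p$ and $q$ it generates a circle action with a single fixed point and orbits of bounded length, generalizing the Hopf action on $\mathbb A_8$.

We have not determined a third first integral for $\Spin(7)$. Thus, whilst the curvature of these metrics is given explicitly by \eqref{eq:main}, the analogue of Theorem~\ref{thm:closed} is not claimed for them.
\end{remark}

\end{document}
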